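\documentclass[reqno]{amsart}
\usepackage{amssymb,amsmath,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\g}{{\rm g}}
\newcommand{\Op}{\operatorname{Op}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\veps}{\varepsilon}

\begin{document}

\title[Strichartz estimates on manifolds with boundary]{A larger range of Strichartz estimates for the Schr\"odinger equation on manifolds with boundary}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove scale invariant $L^p_tL^q_x$ estimates for the Schr\"odinger equation with $H^s$ data outside any smooth non-trapping obstacle in $\R^n$, $n\ge2$, whenever $p>2$, $q<\infty$ and $sp>2/(n+1)$. Both Dirichlet and Neumann conditions are allowed. The previous condition, due to Blair, Smith and Sogge, was $sp\ge\max(1,n-2)$. The same improvement holds on compact manifolds with boundary. The main step is to show that dispersion in the tangential directions survives many reflections, with no assumption on the curvature of the boundary.
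\end{abstract}

\maketitle

\section{Introduction}

Throughout, $(\Omega,\g)$ is a smooth Riemannian manifold with boundary, of dimension $n\ge2$, and $\Delta_\g$ is its Dirichlet or Neumann Laplacian. We ask for which exponents the solution $v=\exp(it\Delta_\g)f$ of the Schr\"odinger equation obeys the Strichartz estimate
\begin{equation}\label{stz}
\|v\|_{L^p([0,T];L^q(\Omega))}\le C\|f\|_{H^s(\Omega)}\,,
\end{equation}
where $H^s(\Omega)$ is the domain of $(1-\Delta_\g)^{s/2}$. The estimate is scale invariant when
\begin{equation}\label{scaling}
\frac2p+\frac nq=\frac n2-s\,.
\end{equation}
On $\R^n$ it holds for all such triples with $p>2$, $q<\infty$ and $s\ge0$; see \cite{KT}. Interpolation with conservation of mass leaves the product $sp$ unchanged, so we use $sp$ to measure how far a result falls short of the Euclidean one.

Outside a non-trapping obstacle, Burq, G\'erard and Tzvetkov \cite{BGText} proved a local smoothing inequality and deduced Strichartz estimates with a loss of derivatives. The loss was reduced by Anton \cite{Anton}, and further by the method of \cite{BSS08}. Planchon and Vega \cite{PV} obtained a scale invariant $L^4$ estimate in three dimensions. For general non-trapping obstacles the largest known range is, to our knowledge, still that of Blair, Smith and Sogge \cite{BSS}. They proved \eqref{stz}--\eqref{scaling} for $p>2$, $q<\infty$ and
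\begin{equation}\label{old}
sp\ge\max(1,n-2)\,.
\end{equation}
(The full range was announced in the preprint arXiv:1905.02483, since withdrawn.)

More is known when the curvature of the boundary has a sign. Outside a strictly convex obstacle with Dirichlet conditions, Ivanovici \cite{Iext} proved all the non-endpoint estimates. For the Dirichlet problem in the Friedlander model of a convex domain, she proved semiclassical estimates for $sp\ge2/(2n-1)$ in \cite{Imodel}, and later refined their one-dimensional analogue \cite{I1d}. Her gallery modes \cite{Igal} show that in this model the semiclassical estimates fail for $sp<2/(3n-1)$. For the wave equation, dispersion inside general strictly convex domains is treated in \cite{ILLP,IS}. These works use Airy function parametrices and require the curvature not to vanish.

Our main result improves \eqref{old} in every dimension, under the hypotheses of \cite{BSS}.

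\begin{theorem}\label{extthm}
Let $\Omega\subset\R^n$, $n\ge2$, be the complement of a compact non-trapping obstacle with smooth boundary, and impose Dirichlet or Neumann conditions. Assume that $p>2$, $q<\infty$ and $s$ satisfy \eqref{scaling} and
\begin{equation}\label{new}
s>\frac{2}{(n+1)p}\,,\qquad\text{that is,}\qquad
\frac1p<\frac{n(n+1)}{2(n+2)}\Bigl(\frac12-\frac1q\Bigr).
\end{equation}
Then \eqref{stz} holds for every finite $T$, and also for $T=\infty$ in the Dirichlet case.
\end{theorem}

On compact manifolds we obtain, in the same range, the bounds that Burq, G\'erard and Tzvetkov \cite{BGT} proved in the absence of a boundary.

\begin{theorem}\label{intthm}
Let $\Omega$ be a compact Riemannian manifold with boundary, and let $p,q,s$ be as in Theorem \ref{extthm}. For either boundary condition and every finite $T$,
$$
\|\exp(it\Delta_\g)f\|_{L^p([0,T];L^q(\Omega))}\le C\|f\|_{H^{s+\frac1p}(\Omega)}\,.
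$$
\end{theorem}

The proof also lowers the losses $\frac1{3p}$ and $\frac4{3p}$ for critical pairs given in \cite{BSS08,BSS}.

\begin{corollary}\label{critcor}
Let $2<p<\infty$, $\frac2p+\frac nq=\frac n2$ and $T<\infty$. Then \eqref{stz} holds for $s>\frac1{(n+2)p}$ outside a non-trapping obstacle, and for $s>\frac1p+\frac1{(n+2)p}$ on a compact manifold with boundary.
\end{corollary}

When $n=2$, condition \eqref{new} is the interior of the range known for the Friedlander model, now for every boundary. When $n\ge3$ the range of \cite{Imodel} for that model remains larger. We do not reach the gallery mode threshold $2/(3n-1)$, but our threshold is within a factor of three of it in all dimensions.

Following \cite{SS,BSS}, we double the manifold and split the solution according to its angle $\theta$ with the boundary. A wave at angle $\theta$ may reflect $\theta^{-1}$ times on the semiclassical time scale, and \eqref{old} results from estimating each reflection separately. We prove instead that dispersion in the $n-1$ tangential directions persists across the reflections. Where the curvature is nearly constant along a ray, we localize in quantities that are almost conserved by the reflected flow. These come from a finite order version of Melrose's normal form for glancing hypersurfaces \cite{Mel}. The remaining times, near the zeros of the curvature, are few, and we treat them by induction on the length of the time interval.

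Section 2 reduces the theorems to an estimate on $\R^n$. Section 3 introduces the angular decomposition and treats waves that reflect at most once. Section 4 contains the induction, granted one proposition on glancing waves. That proposition is proved in Sections 5 and 6.

We write $x=(x',x_n)$ and $D=-i\partial$, and $1_\pm$ is the indicator function of $\{\pm x_n>0\}$. Implicit constants never depend on the frequency or on the dyadic parameters. For operators, $O(\cdot)$ refers to the norm on $L^2$. We fix an even function $\phi\in C_c^\infty((-2,2))$ equal to $1$ on $[-1,1]$.

\section{Preliminary reductions}

The case $p=\infty$ is Sobolev embedding, so let $p<\infty$. Put $\delta=\frac12-\frac1q$. Then $s=n\delta-\frac2p$, and \eqref{new} reads
\begin{equation}\label{new2}
(n+2)s>n\delta\,.
\end{equation}
All of our results come from the following semiclassical estimate.

\begin{theorem}\label{semithm}
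Let $\Omega$ be compact and let $p,q,s$ be as in Theorem \ref{extthm}. If $v(t,\cdot)$ has spectrum in $[\frac14\lambda^2,4\lambda^2]$ for $-\Delta_\g$, $\lambda\ge1$, then on $[0,\lambda^{-1}]\times\Omega$
\begin{equation}\label{semi}
\|v\|_{L^pL^q}\lesssim\lambda^{s+\frac12}\|v\|_{L^2L^2}+\lambda^{s-\frac12}\|(i\partial_t+\Delta_\g)v\|_{L^2L^2}\,.
\end{equation}
\end{theorem}

We quote two implications from \cite[\S2]{BSS}. Each is proved there for a fixed triple with $p>2$, $q<\infty$, $s\ge0$, and neither uses \eqref{old}.

The first is that \eqref{semi} implies the estimates of Theorems \ref{extthm} and \ref{intthm}. This uses local smoothing and Littlewood--Paley theory, and applies equally when $s$ exceeds the value in \eqref{scaling}. It therefore gives Corollary \ref{critcor} as well. Indeed, for a critical pair $(p,q)$, apply Theorem \ref{semithm} to $(\tilde p,q)$ with $1/\tilde p$ just below $\frac{n+1}{(n+2)p}$. H\"older's inequality in $t$ then yields \eqref{semi} for $(p,q)$ with $s=1/p-1/\tilde p$.

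The second is obtained by reflection in boundary normal coordinates. Let $(\g^{ij})_{i,j<n}$ be smooth, real and symmetric on $\R^n$, equal to $\delta^{ij}$ for $|x|>1$, and within a small constant $c_0$ of $\delta^{ij}$ in $C^1$. Set $\Delta_*=\partial_n^2+\sum\partial_i\g^{ij}(x',|x_n|)\partial_j$. Then \eqref{semi} follows once we know, for all such $\g^{ij}$, that
\begin{equation}\label{chart}
\|u\|_{L^pL^q}\lesssim\mu^{s+\frac12}\|u\|_{L^2L^2}+\mu^s\|(i\partial_t+\Delta_*)u\|_{L^1L^2}
\end{equation}
on $[0,\mu^{-1}]\times\R^n$ when $u$ has spatial frequencies in $[\frac12\mu,\frac52\mu]$. In \cite[Lemma 2.2]{BSS} the coefficients are truncated to frequencies $\lesssim\mu$. This changes $\Delta_*u$ by $O(\mu\|u\|_{L^2})$, which the first term absorbs.

Let $h=\mu^{-1}$, which we may take to be small, and define
$$
r(x,\xi')=|\xi'|^2+\phi(|\xi'|/10)\sum(\g^{ij}(x)-\delta^{ij})\xi_i\xi_j\,.
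$$
Then $\partial_{\xi'}^2r=2I+O(c_0)$. Let $R(x_n)$ be the semiclassical Weyl quantization of $r$ in $(x',\xi')$, and put
$$
L=hD_t+h^2D_n^2+R(|x_n|)\,,\qquad L_\pm=hD_t+h^2D_n^2+R(\pm x_n)\,.
$$
Denote the corresponding unitary propagators by $U(t)$ and $U_\pm(t)$. With $\beta=\phi(|hD'|/3)$, set
$$
\|F\|_Y=h^{n\delta-\frac1p}\|\beta F\|_{L^p(\R;L^q(\R^n))}\,.
$$
After rescaling time by $h$, Duhamel's formula reduces \eqref{chart} to
\begin{equation}\label{goal}
\|1_{[0,1]}(t)\,\phi(hD_n/4)\,U(t)f\|_Y\lesssim\|f\|_{L^2}\,.
\end{equation}
By Bernstein's inequality we may decrease $q$ as long as \eqref{new2} holds. We thus assume that $s<\delta$.

The operators $L_\pm$ have smooth coefficients, and for $|\xi'|\le10$ and bounded $\xi_n$ they agree up to $O(h)$ with Schr\"odinger operators for smooth metrics. So by the semiclassical estimates of \cite{BGT,ST}, inequality \eqref{goal} holds for $U_\pm$ whenever $p>2$, $q<\infty$ and $s=0$, with $4$ replaced by any constant.

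We measure approximate solutions in the norm
$$
\|w\|_{X_T}^2=T^{-1}\|w\|_{L^2(\R^{1+n})}^2+Th^{-2}\|Lw\|_{L^2(\R^{1+n})}^2\,,
$$
and define $X_T^\pm$ in the same way from $L_\pm$. If $I$ runs over a partition of $\R$ into intervals of length $T$, the energy inequality gives
\begin{equation}\label{energy}
\sum_I\bigl(\|w\|_{L^\infty(I;L^2)}+h^{-1}\|Lw\|_{L^1(I;L^2)}\bigr)^2\lesssim\|w\|_{X_T}^2\,.
\end{equation}
Since $p\ge2$, a smooth partition of unity in $t$ reduces any bound from $X_T$ to $Y$ for an operator acting at fixed time to functions supported in $|t|\le T$.

Finally we recall the calculus that we need; see \cite[Ch.~4]{Zw}. For $\rho\lesssim1$, let $S_\rho$ be the class of symbols with $|\partial^\alpha a|\lesssim\rho^{-|\alpha|}$, and let $\Op$ denote left quantization. We will always have $h/\rho^2\lesssim h^c$ for some $c>0$. For $a,b\in S_\rho$ the operator $\Op(a)$ is bounded, and modulo $O(h/\rho^2)$
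\begin{equation}\label{calc}
\Op(a)\Op(b)\equiv\Op(ab),\quad\Op(a)^*\equiv\Op(\bar a),\quad
\tfrac ih[\Op(\ell),\Op(a)]\equiv\Op(\{\ell,a\}).
\end{equation}
Here $\ell$ has bounded derivatives of order two and higher; polynomial growth is allowed if $a$ has bounded support. Up to $O(h^\infty)$, a product has a symbol in $S_\rho$ supported in the intersection of the supports. These facts also hold for symbols whose values are rows or columns in $\ell^2$. Note that $R=\Op(r)+O(h)$.

\section{Angular localization}

Let $P_\theta=\phi(hD_n/\theta)\phi(x_n/\theta^2)$, and let $\theta_0$ be the least power of $2$ exceeding $h^{1/4}$. Summing over dyadic $\theta$,
$$
\phi(hD_n/4)=\phi(hD_n/4)\bigl(1-\phi(x_n/16)\bigr)+\sum_{\theta_0\le\theta\le2}(P_{2\theta}-P_\theta)+P_{\theta_0}\,.
$$
Applied to $U(t)f$, the first term solves the free equation up to $O(h)$, so the Euclidean estimates handle it. Let $B$ be one of the other terms, with $\theta=\theta_0$ for the last. We call $B$ \emph{dyadic} if $B=P_{2\theta}-P_\theta$. Define
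$$
Q(T)=\sup_{\|f\|_{L^2}=1}\|1_{[0,T]}(t)BU(t)f\|_Y\,.
$$
We will find $\alpha=\alpha(n,p,q)>0$ such that
\begin{equation}\label{Qgoal}
Q(1)\lesssim\theta^{\alpha/2}\,,
\end{equation}
and \eqref{goal} follows by summation. The function $Q$ is nondecreasing. By Duhamel's formula and \eqref{energy}, $Q(T)$ is comparable to the norm of $B:X_T\to Y$, and
\begin{equation}\label{short}
\|1_IBw\|_Y\lesssim Q(|I|)\|w\|_{X_T}\qquad\text{if }|I|\le T\,.
\end{equation}

The range of $\beta B$ has frequencies in a set of measure $O(\theta h^{-n})$. By Bernstein's inequality, operators on $L^2(\R^n)$ of norm $O(h^\infty)$ may therefore be neglected. The same inequality and the estimates for $U_\pm$ give
\begin{equation}\label{smooth}
\|Bw\|_Y\lesssim\theta^{s/n}\|w\|_{X_T^\pm}\,,\qquad T\le2\,.
\end{equation}
This bound, and everything in the rest of this section, holds for all $2<p<\infty$, $q<\infty$ with $s\ge0$.

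Write $\zeta=(x',\xi')$ and
$$
r_0(\zeta)=r(x',0,\xi')\,,\qquad\kappa(\zeta)=\partial_{x_n}r(x',0,\xi')\,.
$$
Thus $\kappa$ is compactly supported, and for $|\xi'|\le10$ it is a multiple of the second fundamental form. Let $H$ be the Hamilton field of $r_0$ and $\Phi_t$ its flow.

Suppose that $0<T\le2$, $K>0$, and that $\omega=KT$ satisfies $\omega^2T\ge h^{1-c}$ for some fixed $c>0$. A \emph{$(T,K)$-cutoff} is an operator
$$
\Pi=\phi_1(hD_n/\omega)\,\phi_2(x_n/\omega T)\Op(a)\,,
$$
where $\phi_1,\phi_2\in C_c^\infty(\R)$ are fixed and $a=a(\zeta)$ satisfies
\begin{equation}\label{adm}
a,\;THa\in S_{\min(K,1)}\,,\qquad|\kappa|\lesssim K\ \text{ on }\supp a\,.
\end{equation}
We also require that some $\tilde a$ satisfying \eqref{adm} equal $1$ near $\supp a$. We call $\Pi$ \emph{interior} if $0\notin\supp\phi_2$, and \emph{transversal} if $0\notin\supp\phi_1$. Since $h/\omega\le\omega T$, we have $x_n^j\Pi=O((\omega T)^j)$.

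\begin{lemma}\label{commlem}
The commutators $[L,\Pi]$ and $[L_\pm,\Pi]$ are $O(h/T)$. In particular $\Pi$ is bounded on $X_T$ and on $X_T^\pm$.
\end{lemma}

\begin{proof}
Write $R$ for $R(|x_n|)$ or $R(\pm x_n)$. The commutator is
$$
[R,\phi_1]\phi_2\Op(a)+\phi_1[h^2D_n^2,\phi_2]\Op(a)+\phi_1\phi_2[R,\Op(a)]\,.
$$
By Taylor's formula and \eqref{adm}, for all real $y,y'$,
\begin{equation}\label{lip}
\|(R(y)-R(y'))\Op(a)\|\lesssim|y-y'|\,(K+|y|+|y'|)\,.
\end{equation}
The kernel of $\phi_1(hD_n/\omega)$ has width $h/\omega\le\omega T\lesssim K$, so Schur's test bounds the first term by $Kh/\omega=h/T$. The second is $O(h/T+h^2/(\omega T)^2)=O(h/T)$. In the third, the symbol $\{r-r_0,a\}$ is of size $O(1)$ on $\supp\phi_2$, so \eqref{calc} and \eqref{adm} give $O(h/T)$.
\end{proof}

\begin{lemma}\label{translem}
If $\Pi$ is interior or transversal, then $\|B\Pi w\|_Y\lesssim\theta^{s/n}\|w\|_{X_T}$.
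\end{lemma}

\begin{proof}
If $\phi_2$ is supported where $\pm x_n>0$, then $\Pi L=\Pi L_\pm$. Hence $\Pi$ maps $X_T$ to $X_T^\pm$, and \eqref{smooth} applies.

In the transversal case we may assume that $\supp\phi_1\subset(0,\infty)$ and that $w$ is supported in $|t|\le T$. We first show that if $u$ has $hD_n$-frequencies in $[c\omega,C\omega]$, then
\begin{equation}\label{flux}
\omega^{\frac12}\|u|_{x_n=0}\|_{L^2}+\omega^{-\frac12}\|hD_nu|_{x_n=0}\|_{L^2}\lesssim\|u\|_{X_T}\,,
\end{equation}
and likewise for $X_T^\pm$. Let $m=(\omega/h)^{1/2}m_0(\omega x_n/h)$, where $m_0$ is a real, even Schwartz function with $m_0(0)=1$ and $\supp\hat m_0\subset[-\frac c2,\frac c2]$. A primitive $m_1$ of $m^2$ is bounded, and $\frac ih[L,m_1]=2m\,hD_n\,m$. Therefore
$$
\omega\|mu\|_{L^2}^2\lesssim\langle hD_n(mu),mu\rangle\lesssim h^{-1}\|u\|_{L^2}\|Lu\|_{L^2}\le\|u\|_{X_T}^2\,.
$$
Bernstein's inequality in $x_n$, applied to $mu$, gives \eqref{flux}.

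Now let $u=\Pi w$. Take a slightly larger transversal cutoff $\tilde\Pi$ with $\tilde\Pi^*\Pi=\Pi+O(h^\infty)$. It suffices to estimate $u_\pm=\tilde\Pi^*1_\pm u$, and these satisfy
$$
L_\pm u_\pm=\tilde\Pi^*1_\pm Lu+[L_\pm,\tilde\Pi^*]1_\pm u+F\,,\qquad F=\tilde\Pi^*[h^2D_n^2,1_\pm]u\,.
$$
The first two terms have $L^1L^2$ norm $O(h\|w\|_{X_T})$, so Duhamel's formula and \eqref{smooth} handle them. The term $F(t)$ depends only on the two traces of $u$ at time $t$. Its pairing with $U_\pm(t)f$ is $h$ times the boundary term in Green's formula for $u$ and $\tilde\Pi U_\pm f$. By \eqref{flux} for $\phi(t/T)\tilde\Pi U_\pm f$, the map from the traces, normalized as in \eqref{flux}, to $h^{-1}\int U_\pm(-t)F(t)\,dt$ is bounded from $L^2([-T,T]\times\R^{n-1})$ to $L^2(\R^n)$. Compose it with $BU_\pm(t)$ and use \eqref{smooth}. As $p>2$, the Christ--Kiselev lemma \cite{CK} gives the same bound for the retarded integral. Finally apply \eqref{flux} to $u$.
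\end{proof}

The lemma remains true with $\phi(hD_n/4\theta)$ in place of $B$, since \eqref{smooth} does. A dyadic $B$ equals $\phi(hD_n/4\theta)B$, and is the sum of an interior and a transversal $(\theta,1)$-cutoff with $a=1$. Hence $Q(\theta)\lesssim1$, and adding $\theta^{-1}$ intervals gives
\begin{equation}\label{crude}
Q(1)\lesssim\theta^{-1/p}\qquad\text{for dyadic }B\,.
\end{equation}
This is the kind of bound used in \cite{BSS}. It proves \eqref{Qgoal} when $\theta$ is bounded below, so from now on $\theta$ is as small as we please.

\section{Induction on the time scale}

We use three constants, chosen in this order: $A\ge9$ depending on $(n,p,q)$, a large integer $M$, and a small $\veps>0$. Let $J\ge2AM$ be an integer, fixed before $\veps$, and set
$$
\sigma=\theta^\veps\,,\qquad h_1=\max(h,\theta^A)\,,\qquad\text{so that }\ \theta^A\le h_1\le\theta^4\,.
$$
We localize in phase space only to the precision allowed by $h_1$. This makes every loss a power of $\theta$ rather than of $h$. The notation $F\lessapprox F'$ means $F\lesssim\sigma^{-C}F'$, where the exponent $C$ does not depend on $\veps$, although the implicit constant may. We consider time scales
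\begin{equation}\label{Trange}
\sigma^2h_1^{1/3}\le T\le\theta^{1/M}\,,
\end{equation}
and take $\veps$ so small that $T\le\sigma^C$ for each such exponent $C$ that occurs. Put
$$
\omega_T=\sigma^{-M}(h_1/T)^{1/2}\,,\qquad K_T=\omega_T/T\,.
$$
Then, for some $c>0$,
\begin{equation}\label{params}
\theta^{A/2}\le\omega_T\le\sigma^{-M-1}h_1^{1/3}\le\theta\,,\quad
T^J\le\sigma^{2J}K_T\,,\quad
\frac{h}{\omega_T^2T}\le\min(\sigma^{2M},h^c)\,.
\end{equation}
For the last bound, note that the left side is $\sigma^{2M}h/h_1$, and that either $h_1\ge h^{1/2}$ or $\theta\le h^{1/2A}$.

The size of the curvature over a time $T$ is measured by
$$
k_T=\Bigl(\sum_{j=0}^{J-1}T^{2j}\kappa_j^2\Bigr)^{1/2},\qquad\kappa_j=H^j\kappa\,.
$$
If $K\ge T^J$, any $C_c^\infty$ function of the vector $(T^j\kappa_j/K)_{j<J}$ satisfies \eqref{adm}. For $K=2^iK_T$, $i\ge0$, we therefore have $(T,K)$-cutoffs
\begin{align*}
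\Pi_{\le K}&=\phi(hD_n/KT)\,\phi(x_n/KT^2)\Op\bigl(\phi(k_T/K)\bigr)\,,\\
\Pi_K&=\phi(hD_n/KT)\,\phi(x_n/KT^2)\Op\bigl(\phi(k_T/2K)-\phi(k_T/K)\bigr)\,.
\end{align*}
The operator $\Pi_K$ vanishes unless $K\lesssim1$, which leaves $O(|\log\theta|)$ values of $K$.

\begin{lemma}\label{declem}
For $T$ as in \eqref{Trange}, $\ \|Bw-\sum_KB\Pi_Kw\|_Y\lessapprox\theta^{s/n}\|w\|_{X_T}$.
\end{lemma}

\begin{proof}
Once $KT^2\ge1$ we have $B\Pi_{\le K}=B+O(h^\infty)$. The operator $\Pi_{\le2K}-\Pi_{\le K}-\Pi_K$ is the sum of an interior and a transversal cutoff. By telescoping and Lemma \ref{translem}, only $B\Pi_{\le K_T}$ remains.

If $h_1=h$, then \eqref{lip} gives $(L-L_+)\Pi_{\le K_T}=O(\omega_T^2)=O(\sigma^{-2M}h/T)$, and we use \eqref{smooth}. If $h_1>h$, then $B$ is dyadic, and $\omega_T\le\theta^{5/2}$ because $A\ge9$. Both $P_\theta$ and $P_{2\theta}$ then fix $\Pi_{\le K_T}$ up to $O(h^\infty)$, so $B\Pi_{\le K_T}$ is negligible.
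\end{proof}

The next result concerns glancing waves along which $\kappa$ is nearly constant. It is proved in Sections 5 and 6, where $A$ and $\alpha\in(0,s/n]$ are chosen in terms of $(n,p,q)$.

\begin{proposition}\label{glance}
Let $T$ satisfy \eqref{Trange} and let $K_T\le K\lesssim1$. Let $\Pi$ be a $(T,K)$-cutoff such that
\begin{equation}\label{good}
|\kappa|\approx K\,,\qquad T^j|\kappa_j|\lesssim\sigma^jK\quad(1\le j<J)\qquad\text{on }\supp a\,.
\end{equation}
Then $\|B\Pi w\|_Y\lesssim\bigl(Q(\sigma^MT)+\sigma^{-C}\theta^\alpha\bigr)\|w\|_{X_T}$, with $C$ independent of $\veps$.
\end{proposition}

Fix $T\in[h_1^{1/3},\theta^{1/M}]$ and $K$, and let $v=\Pi_Kw$ with $\|w\|_{X_T}=1$. Let $\tilde a$ be a smooth function of $k_T/K$, supported where $k_T\approx K$ and equal to $1$ near $\{K\le k_T\le4K\}$. Split it as
$$
\tilde a=\gamma+b\,,\qquad\gamma=\tilde a\,\phi(k_{\sigma T}/2\kappa)\,,
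$$
where $\gamma=0$ if $\kappa=0$. Then $v=\Op(\gamma)v+\Op(b)v$ up to a negligible error. We have $k_{\sigma T}\le4|\kappa|$ on $\supp\gamma$ and $k_{\sigma T}\ge2|\kappa|$ on $\supp b$.

The factor $\phi(k_{\sigma T}/2\kappa)$ is smooth and homogeneous of degree zero in the vector $((\sigma T)^j\kappa_j)_{j<J}$. On $\supp\tilde a$ this vector has length $k_{\sigma T}\gtrsim K_1:=\sigma^JK$, and its derivative along $\sigma TH$ is $O(k_{\sigma T})$. Hence $\gamma$, $b$, $\sigma TH\gamma$ and $\sigma THb$ belong to $S_{K_1}$. For any $e\in S_{K_1}$, \eqref{calc} gives
\begin{equation}\label{egorov}
\bigl\|\tfrac ih[L,\Op(e)]v-\Op(He)v\bigr\|_{L^2}\lesssim K_1^{-1}\|x_nv\|_{L^2}+\|v\|_{L^2}\lesssim\|w\|_{L^2}\,,
\end{equation}
since $KT^2\le K_1$ and $h/K_1^2\le\sigma$.

\begin{lemma}\label{badlem}
We have $\|\Op(b)v\|_{X_{\sigma T}}\lesssim1$.
\end{lemma}

\begin{proof}
We first show that, for every $\zeta$,
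\begin{equation}\label{sojourn}
\bigl|\{t\in[-1,1]:\Phi_{Tt}\zeta\in\supp b\}\bigr|\lesssim\sigma\,.
\end{equation}
Let $\pi(t)$ be the Taylor polynomial of degree $J-1$ of $\kappa(\Phi_{Tt}\zeta)$ at $0$. Then $T^j\kappa_j(\Phi_{Tt}\zeta)=\pi^{(j)}(t)+O(T^J)$, and $T^J\ll K_1$ by \eqref{params}. On the set in \eqref{sojourn} it follows that $|\pi(t)|<\sum_{j\ge1}\sigma^j|\pi^{(j)}(t)|$. At distance $d$ from the complex zeros of $\pi$ one has $|\pi^{(j)}/\pi|\le(J/d)^j$. So the set lies within $O(\sigma)$ of these zeros, which proves \eqref{sojourn}.

Let $e\in S_{K_1}$ be real and supported in $\supp b$. Define
$$
f=\int_0^T(1-t/T)\,e^2\circ\Phi_{-t}\,dt\,,\qquad\text{so that}\qquad
Hf=e^2-\frac1T\int_0^Te^2\circ\Phi_{-t}\,dt\,.
$$
By \eqref{sojourn}, $f\in\sigma TS_{K_1}$ and $Hf-e^2\in\sigma S_{K_1}$. Using \eqref{calc} and \eqref{egorov},
\begin{align*}
\|\Op(e)v\|_{L^2}^2&\lesssim h^{-1}|\langle[L,\Op(f)]v,v\rangle|+\sigma\|w\|_{L^2}^2\\
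&\lesssim\sigma Th^{-1}\|Lv\|_{L^2}\|v\|_{L^2}+\sigma\|w\|_{L^2}^2\lesssim\sigma T\,.
\end{align*}
Taking $e=b$ bounds the first part of the $X_{\sigma T}$ norm. Taking $e=\sigma THb$ and using \eqref{egorov} for $b$ gives $h^{-1}\|L\Op(b)v\|_{L^2}\lesssim(\sigma T)^{-1/2}$, which bounds the second.
\end{proof}

\begin{proof}[Proof of \eqref{Qgoal}, assuming Proposition \ref{glance}]
Let $T'=\sigma^2T$. By \eqref{egorov} we have $\|\Op(\gamma)v\|_{X_{T'}}\lesssim\sigma^{-1}$. Apply Lemma \ref{declem} at scale $T'$ to this function. In each resulting $(T',K')$-cutoff we may multiply the tangential symbol by $\phi(k_{\sigma T}/8\kappa)$, with negligible error, because this factor equals $1$ near $\supp\gamma$. On the support of the new symbol,
$$
K'\approx k_{T'}\,,\qquad|\kappa|\le k_{T'}\le k_{\sigma T}\le16|\kappa|\,.
$$
It is a $C_c^\infty$ function of $((\sigma T)^j\kappa_j/K')_{j<J}$ with uniform bounds, and so it satisfies \eqref{adm} and \eqref{good} for $(T',K')$. Thus Proposition \ref{glance} applies. Together with Lemmas \ref{declem} and \ref{badlem} it gives
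\begin{equation}\label{recur}
Q(T)\lesssim|\log\theta|^2\bigl(Q(\sigma T)+\sigma^{-1}Q(\sigma^MT)+\sigma^{-C}\theta^\alpha\bigr)\,,\qquad h_1^{1/3}\le T\le\theta^{1/M}.
\end{equation}

When $T=h_1^{1/3}$ we have $K_T=\sigma^{-M}$, so every $\Pi_K$ vanishes. Hence $Q(T)\lessapprox\theta^\alpha$ for $T\le h_1^{1/3}$. Iterate \eqref{recur} from $T=\theta^{1/M}$ until this range is reached. There are at most $A/\veps$ steps. Along any branch of the iteration the middle term is used at most $1+A/(M\veps)$ times, at a total cost of at most $\sigma^{-1}\theta^{-A/M}$. Therefore
$$
Q(1)\lesssim\theta^{-1/M}Q(\theta^{1/M})\lesssim|\log\theta|^{2A/\veps}\,\theta^{\alpha-(A+1)/M-C\veps}\,.
$$
Taking $M$ large and then $\veps$ small yields \eqref{Qgoal}.
\end{proof}

\section{Conserved quantities near glancing}

We begin the proof of Proposition \ref{glance}. Let $w$ be supported in $|t|\le T$ with $\|w\|_{X_T}=1$, and let $v=\Pi w$. Set
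$$
\omega=KT\lesssim T\,,\qquad\hbar=\frac h{\omega^2T}\,,\qquad\rho=\frac{\omega_T}\omega\,.
$$
By \eqref{params}, $\theta^{A/2}\le\rho\le1$ and $\hbar/\rho^2\le\min(\sigma^{2M},h^c)$. We first split $v$ into tubes around boundary geodesics, and then split each tube into cells of relative size $\rho$.

Let $\psi$ denote a real $C_c^\infty$ function, in any number of variables, whose integer translates have squares summing to $1$. Let $\mathcal D\zeta=(x'/\omega T,\xi'/\omega)$, and for $\nu\in\Z^{2n-2}$ put
$$
\psi_\nu(t,\zeta)=\psi(\mathcal D\Phi_{-t}\zeta-\nu)\,,\quad\Psi_\nu=\Op(\psi_\nu)\,,\quad
\zeta_\nu(t)=(x'_\nu(t),\xi'_\nu(t))=\Phi_t\mathcal D^{-1}\nu\,.
$$
We keep only those $\nu$ for which $\supp\psi_\nu$ meets $\supp a$ at some time $|t|\le T$. For $|t|\lesssim T$, the derivatives of positive order of $\mathcal D\Phi_t\mathcal D^{-1}$ are bounded. So in the variables $\mathcal D\zeta$ the family $(\psi_\nu)$ is an $\ell^2$-valued symbol in $S_1$, with semiclassical parameter $\hbar$. Since $(\partial_t+H)\psi_\nu=0$, \eqref{calc} shows that the family $\frac ih[L,\Psi_\nu]$ has norm $O(1/T+|x_n|/\omega T)$ at height $x_n$. It follows that
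\begin{equation}\label{tubes}
\begin{gathered}
\sum_\nu\|\Psi_\nu v\|_{X_T}^2\lesssim1\,,\qquad
\Bigl\|v-\sum_\nu\Psi_\nu^2v\Bigr\|_{L^2}\lesssim\hbar\,T^{1/2}\,,\\
\Bigl\|\sum_\nu\Psi_\nu v_\nu\Bigr\|_{X_T}^2\lesssim\sum_\nu\|v_\nu\|_{X_T}^2\,,
\end{gathered}
\end{equation}
the last for any $v_\nu$ supported where $|t|\lesssim T$ and $|x_n|\lesssim\omega T$.

Fix $\nu$ and pass to a frame moving with $\zeta_\nu$, by writing
$$
u(t,x)=(\omega T)^{-\frac n2}e^{\frac ih(\xi'_\nu\cdot(x'-x'_\nu)+\varphi_\nu)}\,
\tilde u\Bigl(\frac tT,\frac{x'-x'_\nu}{\omega T},\frac{x_n}{\omega T}\Bigr),
$$
where $\dot\varphi_\nu=\xi'_\nu\cdot\dot x'_\nu-r_0(\zeta_\nu)$. In this frame we drop the tildes, quantize with $\hbar$, and write $L,L_+$ for $\omega^{-2}L,\omega^{-2}L_+$. The $X_T$ norm becomes $\|u\|_X^2=\|u\|_{L^2}^2+\hbar^{-2}\|Lu\|_{L^2}^2$. Only bounded $t$ will matter, so we freeze the coefficients for large $|t|$.

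The change of frame removes the constant term and the terms linear in $\zeta$ from the Taylor expansion of $r$ at $\zeta=\zeta_\nu$, $x_n=0$. The second order remainder, divided by $\omega^2$, is a quadratic form in $(Tx,\xi')$. Its coefficients are functions of $(Tt,\omega Tx,\omega\xi')$ with bounded derivatives. Thus $L_+=\Op(\ell)+O(\hbar)$, where
\begin{equation}\label{ell}
\ell=\tau+\xi_n^2+G(\xi')+\bar\kappa(t)x_n+TV(t,x,\xi')\,,\qquad\bar\kappa(t)=K^{-1}\kappa(\zeta_\nu(Tt))\,.
\end{equation}
Here $G$ is a quadratic form close to $|\xi'|^2$. On bounded sets, for each $N$, $V$ is within $O(T^N)$ in $C^\infty$ of a polynomial with bounded coefficients. At some time $\zeta_\nu$ is within $O(KT)$ of $\supp a$. So \eqref{good}, \eqref{params} and Taylor's formula give
\begin{equation}\label{kbar}
|\bar\kappa(0)|\approx1\,,\qquad|\bar\kappa^{(j)}(t)|\lesssim\sigma^j\quad\text{for }j\ge1,\ |t|\lesssim1\,.
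\end{equation}
The operator $L$ is obtained from $L_+$ by replacing $x_n$ with $|x_n|$.

We now construct $2n-1$ functions that are almost constant along reflected rays. They depend on $\xi_n$ to leading order through $x_n\xi_n$, the compressed variable familiar from the propagation theory of Melrose and Sj\"ostrand \cite{MS}.

\begin{lemma}\label{invlem}
For every $N$ there are polynomial maps $Z=(Z^1,Z^2,Z^3)$ and $m$ of $(t,x,\tau,\xi)$, with values in $\R^{n-1}\times\R^{n-1}\times\R$ and with degrees and coefficients $O_N(1)$, such that
\begin{enumerate}
\item[(a)] $Z=Z_0+x_n\xi_nZ_1+x_n^2Z_2$, with $Z_0,Z_1$ independent of $(x_n,\xi_n)$;
\item[(b)] $Z^1=x'-t\nabla G(\xi')+O(T)$, $\;Z^2=\xi'+O(T)$ and $Z^3=-\tau-G(\xi')+O(\sigma)$, coefficient by coefficient;
\item[(c)] $\{\ell,Z\}=m\ell+O(\sigma^N)$ in $C^\infty$ on bounded sets.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $k=\bar\kappa(0)$ and $\ell_0=\tau+\xi_n^2+G+kx_n$. By \eqref{ell} and \eqref{kbar}, at the cost of an error allowed in (c), we may assume that $\ell_1=\ell-\ell_0$ is a polynomial in $(t,x,\xi')$ with coefficients $O(\sigma)$. Let $\mathcal Z$ be the space of scalar polynomials of the form (a). Let $\mathcal E$ be the space of polynomials whose restriction to $x_n=0$ is even in $\xi_n$. Both $\{\ell_0,\cdot\}$ and $\{\ell_1,\cdot\}$ map $\mathcal Z$ to $\mathcal E$. We claim that for each $F\in\mathcal E$ there are $Z_F\in\mathcal Z$ and $m_F\in\mathcal E$ with
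\begin{equation}\label{homol}
\{\ell_0,Z_F\}=F+m_F\ell_0\,.
\end{equation}

Use $y=x'-t\nabla G$ and $E=-\tau-G$ as coordinates in place of $x'$ and $\tau$. Then
$$
\ell_0=\xi_n^2+kx_n-E\,,\qquad\{\ell_0,\cdot\}=\partial_t+2\xi_n\partial_{x_n}-k\partial_{\xi_n}\,,
$$
and $y,\xi',E$ are parameters. Work modulo $\ell_0$. Eliminating $x_n$ turns the vector field into $\partial_t-k\partial_{\xi_n}$, which is surjective on polynomials. So \eqref{homol} has a polynomial solution. To it we may add $f(t+\xi_n/k)$, for any polynomial $f$ whose coefficients are polynomials in the parameters.

Eliminating $\xi_n^2$ instead, every class has a unique representative $Z'+\xi_nZ''$ with $Z',Z''$ independent of $\xi_n$. For $f(t+\xi_n/k)$ we find
$$
Z''|_{x_n=0}=\sum_{j\ge0}\frac{E^jf^{(2j+1)}(t)}{k^{2j+1}(2j+1)!}\,.
$$
The right side is an invertible triangular operator applied to $f'$, so it can be made equal to any polynomial. We can therefore choose a solution $Z_F=Z'+\xi_nZ''$ with $Z''=0$ at $x_n=0$. Reduce both sides of \eqref{homol} to this form and compare the coefficients of $\xi_n$ at $x_n=0$. Since $F\in\mathcal E$, we get $\partial_{x_n}Z'=0$ there. Hence $Z_F\in\mathcal Z$, and then $m_F\in\mathcal E$ by \eqref{homol}. This proves the claim. Since $|k|\approx1$, the coefficients of $Z_F$ and $m_F$ are bounded by those of $F$, with a constant depending on the degree.

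Now suppose that $Z\in\mathcal Z$ and $\{\ell,Z\}=m\ell+F$ with $F\in\mathcal E$. Then
$$
\{\ell,Z-Z_F\}=(m-m_F)\ell+\bigl(m_F\ell_1-\{\ell_1,Z_F\}\bigr)\,.
$$
The new error lies in $\mathcal E$ and is smaller by a factor $O(\sigma)$. Start from $Z=y$, $\xi'$ or $E$, with $m=0$, and repeat this $N$ times. The first error is $O(\sigma)$ for $E$. It is $O(T)$ for $y$ and $\xi'$, which Poisson commute with $\bar\kappa(t)x_n$. This gives (b).
\end{proof}

Fix $N\ge A/\veps$, so that $\sigma^N\le\rho$. Let $\iota$ be the reflection $(x_n,\xi_n)\mapsto(-x_n,-\xi_n)$. Take a smooth $\chi$ with $\chi(y)+\chi(-y)=1$ and $\chi(y)=1$ for $y\ge1$, and put
$$
\bar Z=\chi(x_n/\rho)\,Z+\chi(-x_n/\rho)\,Z\circ\iota\,.
$$
By (a), $Z-Z\circ\iota$ is divisible by $x_n^2$. So on bounded sets $\bar Z-Z\in\rho^2S_\rho$ where $x_n\ge-2\rho$, and
\begin{equation}\label{cons}
\{\ell,\bar Z\}-m\ell\in\rho S_\rho\qquad\text{where }x_n\ge-2\rho\,.
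\end{equation}
Let $\eta_1(t,x,\xi)$ be a radial cutoff to a large ball. Let $\eta=\eta_1\phi(\tau/C_1)$, with $C_1$ so large that $|\ell|\gtrsim1+|\tau|$ on the support of $\eta_1^2-\eta^2$. For $z\in\Z^{2n-1}$ define
$$
a_z=\eta\,\psi(\bar Z/\rho-z)\,,\qquad\Gamma_z=\Op(a_z)\,,
$$
where we now quantize in $t$ as well as in $x$. The family $(a_z)$ is an $\ell^2$-valued symbol in $S_\rho$, invariant under $\iota$.

\begin{lemma}\label{celllem}
We have $\sum_z\|\Gamma_zu\|_X^2\lesssim\|u\|_X^2$ and $\|\sum_z\Gamma_zu_z\|_X^2\lesssim\sum_z\|u_z\|_X^2$. If $u=\Psi_\nu v$, then also
$$
\Bigl\|u-\sum_z\Gamma_z^2u\Bigr\|_{L^2}\lesssim\hbar\rho^{-2}\|u\|_X+O(h^\infty)\,.
$$
\end{lemma}

\begin{proof}
By (a), each $\xi_n$-derivative of $a_z$ costs only a factor $1+|x_n|/\rho$. We claim that any $e\in S_\rho$ with this property, and with bounded support in $(t,x,\xi)$, satisfies
\begin{equation}\label{kink}
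1_+\Op(e)(L-L_+)=O(\hbar)\,.
\end{equation}
Indeed $L-L_+=1_-x_nR'$, where $R'$ is a tangential operator whose symbol grows at most linearly. View $\Op(e)R'$ as an integral operator in $x_n$ with operator-valued kernel. Integration by parts in $\xi_n$ bounds the kernel, for every $j$, by a constant times
$$
\langle y_n\rangle\,\hbar^{-1}\Bigl(1+\frac{|x_n-y_n|}{\hbar(1+|x_n|/\rho)}\Bigr)^{-j},\qquad|x_n|\lesssim1\,.
$$
When $x_n>0>y_n$, both $|x_n|$ and $|y_n|$ are at most $d=x_n-y_n$. The bound is then $O(\hbar^{-1}\langle d/\hbar\rangle^{-j})$ for $d\le\rho$, and $O(h^\infty\langle d\rangle^{-\infty})$ for $d\ge\rho$. Multiplying by $|y_n|\le d$ and using Schur's test proves \eqref{kink}. The argument also applies to $\ell^2$-valued $e$.

Let $e_z=\eta\,m\cdot(\nabla\psi)(\bar Z/\rho-z)$. By \eqref{cons}, $\{\ell,a_z\}-\rho^{-1}e_z\ell\in S_\rho$ where $x_n\ge-2\rho$. The operator $1_+\Op(\cdot)$ depends only on the values of the symbol on $x_n>0$, and $\Op(e_z\ell)=\Op(e_z)L_+ +O(\hbar/\rho)$. So, as a row or as a column,
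$$
1_+L\Gamma_z=1_+L_+\Gamma_z=1_+\Op(a_z-i\hbar\rho^{-1}e_z)L_++O(\hbar)\,.
$$
By \eqref{kink} we may replace the last $L_+$ by $L$. The region $x_n<0$ is symmetric, and the two bounds in $X$ follow.

Finally, $\sum\Gamma_z^2=\Op(\eta^2)+O(\hbar/\rho^2)$. For $u=\Psi_\nu\Pi w$ we have $\Op(\eta_1^2)u=u+O(h^\infty)$, because $\Psi_\nu\Pi$ localizes $(x,\xi)$ to a bounded set. With $e=(\eta_1^2-\eta^2)/\ell$, \eqref{kink} gives
$$
1_+\Op(\eta_1^2-\eta^2)=1_+\Op(e)L+O(\hbar)\,,
$$
which is $O(\hbar)$ from $X$ to $L^2$. The same holds for $1_-$.
\end{proof}

Return to the original variables, and write $\Gamma_{\nu,z}$ for the operators of tube $\nu$. Let $\mathcal H$ be the Hilbert space of square summable families $\mathbf w=(w_{\nu,z})$ in $X_T$ supported in $|t|\lesssim T$, and put
$$
W\mathbf w=\sum_{\nu,z}\Psi_\nu\Gamma_{\nu,z}w_{\nu,z}\,.
$$
By \eqref{tubes} and Lemma \ref{celllem}, $W:\mathcal H\to X_T$ is bounded. The family $w_{\nu,z}=\Gamma_{\nu,z}\Psi_\nu v$ has norm $O(1)$, and $v'=v-W\mathbf w$ satisfies
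$$
\|v'\|_{X_T}\lesssim1\,,\qquad\|v'\|_{L^2}\lesssim\sigma^{2M}T^{1/2}\,.
$$
Hence $\|v'\|_{X_{\sigma^MT}}\lesssim1$, and $\|Bv'\|_Y\lesssim Q(\sigma^MT)$. Proposition \ref{glance} is thus reduced to
\begin{equation}\label{Wgoal}
\|BW\|_{\mathcal H\to Y}\lesssim Q(\sigma^MT)+\sigma^{-C}\theta^\alpha\,.
\end{equation}

\section{Dispersive estimates}

We prove \eqref{Wgoal} by duality. The following bound expresses full dispersion in the tangential variables when $h_1=h$. Its proof controls pointwise values by volumes in phase space, in the spirit of \cite{KTZ}.

\begin{lemma}\label{displem}
If $|t-t^*|\ge\sigma^MT$, the kernel $\Lambda$ of $BWW^*B^*$ satisfies
$$
|\Lambda(t,x;t^*,x^*)|\lessapprox h^{-n}\,\theta\,(h_1/T)^{\frac{n-1}2}\,.
$$
\end{lemma}

\begin{proof}
Let $n_{\nu,z}(t,x)$ be the norm of the functional $u\mapsto(B\Psi_\nu\Gamma_{\nu,z}u)(t,x)$ on the corresponding summand of $\mathcal H$. Then
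$$
|\Lambda|\le\sum_{\nu,z}n_{\nu,z}(t,x)\,n_{\nu,z}(t^*,x^*)\,.
$$
The number of terms is polynomial in $1/h$, so errors $O(h^\infty)$ can be dropped. A tube contributes only if $x'_\nu$ passes within $O(\omega T)$ of both points. Since $\partial_{\xi'}^2r_0=2I+O(c_0)$, this determines $\xi_\nu'(t)$ up to $O(\sigma^{-M}\omega)$. So the number of contributing $\nu$ is $\lessapprox1$.

Fix one of them and work in its frame, where $\sigma^M\le|t-t^*|\lesssim1$. Let $\vartheta=\min(1,\theta/\omega)$, so that $\vartheta\ge\rho$. It suffices to show that
\begin{equation}\label{framegoal}
\sum_zn_z(t,x)\,n_z(t^*,x^*)\lessapprox\hbar^{-n}\rho^{n-1}\vartheta\,.
\end{equation}
Indeed, undoing the scaling multiplies the right side by $(\omega T)^{-n}$, and the result is at most $h^{-n}\omega_T^{n-1}\theta$.

Since $\omega_T\le\theta$ and $\omega_TT\le\theta^2$, the factors of $B$ have symbols in $S_\rho$ in this frame. So $B\Psi_\nu\Gamma_z$ has, up to $O(h^\infty)$, a symbol in $S_\rho$ supported in
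$$
\supp a_z\cap\{|x_n|+|\xi_n|\lesssim\vartheta\}\,.
$$
For the bound on $x_n$ we used $\theta^2/\omega T=K(\theta/\omega)^2$. Fix $(t,x)$, and from now on evaluate $\ell$ at $|x_n|$. Partition the symbol smoothly into boxes $\Box$ in $(\tau,\xi)$, with side $\rho$ in $(\tau,\xi')$ and side
$$
d=\min(\vartheta,\rho/\vartheta)\ge\rho
$$
in $\xi_n$. Since $\vartheta d\le\rho$, both $\ell$ and $\bar Z$ are within $O(\rho)$ of constants $\ell_\Box$ and $Z_\Box$ on each box.

The functional belonging to one box has the form $\langle u,F\rangle$, where $F$ has frequencies in $\Box$ and decays rapidly at distance $\hbar/\rho$ from $(t,x)$. By Plancherel's theorem $\|F\|_{L^2}^2\lesssim\hbar^{-n-1}\rho^nd$, and the same holds with any polynomial weight at that scale. As $\ell$ is Lipschitz in $x_n$ and smooth in the other variables, and $\hbar/\rho\le\rho$, the function $\rho^{-1}(L-\ell_\Box)F$ obeys the same bounds with weights in $t$. With $N_0^2=\hbar^{-n}\rho^{n-1}d$, it follows that
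$$
\|F\|_{L^1L^2}+\rho^{-1}\|(L-\ell_\Box)F\|_{L^1L^2}+\hbar\rho^{-1}\|F\|_{L^2}\lesssim N_0\,.
$$
Now $\ell_\Box\langle u,F\rangle=\langle Lu,F\rangle-\langle u,(L-\ell_\Box)F\rangle$, and $\|u\|_{L^\infty L^2}\lesssim\|u\|_X$. Hence
$$
|\langle u,F\rangle|\lesssim N_0\langle\ell_\Box/\rho\rangle^{-1}\|u\|_X\,.
$$
Each box occurs for $O(1)$ values of $z$. Using stars for quantities at $(t^*,x^*)$, we conclude that the left side of \eqref{framegoal} is at most a constant times
\begin{equation}\label{pairs}
N_0^2\sum_{|Z_\Box-Z^*_{\Box^*}|\lesssim\rho}\langle\ell_\Box/\rho\rangle^{-1}\langle\ell^*_{\Box^*}/\rho\rangle^{-1}\,.
\end{equation}

Fix integers $j,j^*$ of size $O(1/\rho)$. We estimate the volume of the set of bounded $(\tau,\xi,\tau^*,\xi^*)$ with
\begin{equation}\label{set}
|\ell-j\rho|+|\ell^*-j^*\rho|+|\bar Z-\bar Z^*|\lesssim\rho\,,\qquad|\xi_n|+|\xi_n^*|\lesssim\vartheta\,.
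\end{equation}
Use $\ell$ as a coordinate in place of $\tau$; the Jacobian is $1$. By Lemma \ref{invlem}(b),
$$
\bar Z^1=x'-t\nabla G(\xi')+O(T),\quad\bar Z^2=\xi'+O(T),\quad
\bar Z^3=\xi_n^2-\ell+\bar\kappa(t)|x_n|+O(\sigma),
$$
with errors in $C^\infty$ as functions of $(\ell,\xi)$. We cut the errors off outside a bounded set, and do the same at the starred point. The map
$$
(\xi',\xi^{*\prime})\mapsto y=(\bar Z^1-\bar Z^{*1},\,\bar Z^2-\bar Z^{*2})
$$
is an $O(T)$ perturbation of an affine map whose linear part has inverse of norm $O(|t-t^*|^{-1})=O(\sigma^{-M})$. It is therefore a diffeomorphism, and its inverse has Jacobian $\lessapprox1$. For fixed $(y,\ell,\ell^*)$, the first two derivatives of $(\xi',\xi^{*\prime})$ in $(\xi_n,\xi_n^*)$ are $\lessapprox T$. Consequently
$$
f(\xi_n,\xi_n^*):=\bar Z^3-\bar Z^{*3}\qquad\text{has Hessian}\quad\operatorname{diag}(2,-2)+O(\sigma)\,.
$$

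On a bounded set, $\{|f|\lesssim\rho\}$ has area $O(\rho\log(2/\rho))$. To see this, note that $\nabla f$ is bi-Lipschitz. The region $|\nabla f|\le\rho^{1/2}$ thus has area $O(\rho)$, and the region $|\nabla f|\approx2^{-i}$ has diameter $O(2^{-i})$. Each partial derivative of $f$ is monotone in its own variable. So the points where $|f|\lesssim\rho$ and that derivative has size $\gtrsim2^{-i}$ meet each line in the corresponding direction in measure $O(2^i\rho)$. Each dyadic region therefore contributes $O(\rho)$.

The set \eqref{set} thus has volume $\lessapprox\rho^{2n}\min(\vartheta^2,\rho)=\rho^{2n}\vartheta d$. A pair of boxes has volume $\rho^{2n}d^2$, so the number of pairs in \eqref{pairs} belonging to $(j,j^*)$ is $\lessapprox\vartheta/d$. Summing in $j$ and $j^*$ costs $\log^2(2/\rho)\lessapprox1$. Hence \eqref{pairs} is $\lessapprox N_0^2\vartheta/d$, which is \eqref{framegoal}.
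\end{proof}

\begin{proof}[Proof of \eqref{Wgoal}]
Divide $\{|t|\lesssim T\}$ into $O(\sigma^{-M})$ intervals of length $\sigma^MT$. For two of them, $I$ and $I^*$, let
$$
\mathcal F=1_I\,\beta BWW^*B^*\beta\,1_{I^*}\,,\qquad
\mathcal N(p,q)=h^{2n\delta-\frac2p}\,\|\mathcal F\|_{L^{p'}L^{q'}\to L^pL^q}\,.
$$
The square of the left side of \eqref{Wgoal} is the norm, normalized in the same way, of the sum of all the $\mathcal F$. By \eqref{short}, each $\mathcal F$ has $\mathcal N(p,q)\lesssim Q(\sigma^MT)^2$. Since $p'\le p$, the sum over equal or adjacent intervals obeys the same bound. It remains to prove $\mathcal N(p,q)\lessapprox\theta^{2\alpha}$ for each of the other pairs.

The function $\log\mathcal N$ is convex in $(1/p,1/q)$, and we have two bounds for it. At fixed times the kernel of $\mathcal F$ is bounded on $L^2$, by \eqref{energy}. Interpolating with Lemma \ref{displem} and using H\"older's inequality in $t$, we get for all $p,q\in[2,\infty]$
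\begin{equation}\label{N1}
\mathcal N(p,q)\lessapprox\theta^{2\delta}(h_1/T)^{(n-1)\delta}(T/h)^{2/p}\,.
\end{equation}
If $B$ is dyadic, \eqref{crude} gives for all $2<p<\infty$, $q<\infty$ with $s\ge0$
\begin{equation}\label{N2}
\mathcal N(p,q)\lesssim\theta^{-2/p}\,.
\end{equation}
We now return to our fixed pair $(p,q)$ and distinguish three cases.

\emph{Case 1: $h_1>h$.} Here $B$ is dyadic and $h_1=\theta^A$. Since $p>2$ and $s>0$, there is $\gamma_1\in(0,1)$, depending only on $(n,p,q)$, such that \eqref{N2} applies to the pair $((1-\gamma_1)p,(1-\gamma_1)q)$. By \eqref{N1} and \eqref{Trange}, $\mathcal N(\infty,\infty)\lessapprox\theta^{A/3}$. Convexity gives $\mathcal N(p,q)\lessapprox\theta^{\gamma_1A/3-1}$. We choose $A=9/\gamma_1$, and the bound is $\theta^2$.

In the other two cases $h_1=h$, and \eqref{N1} becomes
\begin{equation}\label{N3}
\mathcal N(p,q)\lessapprox\theta^{2\delta}(T/h)^{\delta-s}\,.
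\end{equation}

\emph{Case 2: $B=P_{\theta_0}$.} Then $h\approx\theta^4$. Since $s<\delta$, \eqref{N3} gives $\mathcal N(p,q)\lessapprox\theta^{4s-2\delta}$. The exponent is positive by \eqref{new2}.

\emph{Case 3: $h_1=h$ and $B$ is dyadic.} Since $0<s<\delta$, we can write
$$
(1/p,\delta)=(1-\gamma_2)(1/p_0,\delta_0)+\gamma_2(1/p_1,\delta_1)\,,\qquad
\frac2{p_0}=n\delta_0\,,\quad\frac2{p_1}=(n-1)\delta_1\,,
$$
with $0<\gamma_2<1$. For $n=2$ take $\delta_0=\delta_1=\delta$, and for $n\ge3$ take $p_0=p_1=p$. In both cases $p_i>2$ and $\delta_i<\frac12$. The corresponding Sobolev indices are $0$ and $\delta_1$, so $\gamma_2\delta_1=s$ and $(1-\gamma_2)\delta_0=\delta-s$. At the first point \eqref{N2} gives $\theta^{-n\delta_0}$, and at the second \eqref{N3} gives $\theta^{2\delta_1}$. Hence
$$
\mathcal N(p,q)\lessapprox\theta^{2s-n(\delta-s)}=\theta^{(n+2)s-n\delta}\,.
$$
This exponent is positive exactly when \eqref{new2} holds.

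We may therefore take
$$
\alpha=\min\Bigl(1,\ \frac sn,\ 2s-\delta,\ \frac{(n+2)s-n\delta}2\Bigr)>0\,.
$$
This proves \eqref{Wgoal} and Proposition \ref{glance}. Theorem \ref{semithm} follows, and with it Theorems \ref{extthm} and \ref{intthm} and Corollary \ref{critcor}.
\end{proof}

\end{document}
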